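# Concavity of the conformal spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask which sequences occur as the conformal spectrum $\Lambda_1,\Lambda_2,\dots$ of a closed surface. We prove that this sequence is always close to a concave one: it differs from its least concave majorant by a factor at most $1+C(\Lambda_1/\Lambda_k)^{1/5}$, where $C$ is universal. Conversely, concavity is the only restriction on its shape. Up to universal constants, the conformal spectra in genus $\gamma$ are exactly the concave sequences between $k$ and $k+\gamma$. In the regime $\Lambda_k\gg\Lambda_1$, their rescaled limits are exactly the nonnegative nondecreasing concave functions.

## 1. Introduction

Consider a closed connected Riemannian surface $(M,g)$, with Laplace eigenvalues $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$. Its conformal spectrum is the sequence
$$\Lambda_k=\Lambda_k(M,[g])=\sup_{\tilde g\in[g]}\lambda_k(\tilde g)\,A_{\tilde g}(M),$$
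introduced by Colbois and El Soufi [CE]. In this paper we determine the possible shapes of the whole sequence.

The individual terms have been studied closely. They are finite by the work of Yang and Yau [YY] and Korevaar [Ko]. For $k=1$ the supremum is attained by a metric induced by a harmonic map to a sphere (Nadirashvili and Sire [NS], Petrides [Pe]). For larger $k$ the same holds up to bubbling [KNPP2]. The sequence is known on the sphere, where $\Lambda_k=8\pi k$ [KNPP1], and on the projective plane, where $\Lambda_k=8\pi k+4\pi$ [Ka].

For a general conformal class, Colbois and El Soufi proved $\Lambda_{k+1}\ge\Lambda_k+8\pi$, and in particular
$$\Lambda_k\ge 8\pi k. \tag{1.1}$$
Hassannezhad [Ha] proved that on an orientable surface of genus $\gamma$
$$\Lambda_k\le C(k+\gamma), \tag{1.2}$$
with $C$ universal. Kokarev [Kk] bounded $\Lambda_k/k$ in terms of conformal volume.

In large genus there is much room between (1.1) and (1.2), and two questions arise:

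- How are the higher conformal eigenvalues controlled by the lower ones?
- Which sequences between these two bounds are actually conformal spectra?

We answer both, up to universal constants in general and with asymptotically sharp constants when $\Lambda_k\gg\Lambda_1$.

The method does not give exact values of $\Lambda_k$. In particular, it falls short of the conjecture of Kao, Lai and Osting that the supremum over all tori is $8\pi^2/\sqrt3+8\pi(k-1)$. That conjecture was proved for $k=1$ by Nadirashvili [Na] and for $k=2$ by Pigazzini [Pi]. We also do not decide whether the error term in Theorem 2.1 can be removed.

## 2. Notations and results

Write $D(f)=\int_M|\nabla f|^2dA_g$. For a real potential $V\in L^2(M)$, put
$$Q_V(f)=D(f)-\int_M Vf^2\,dA_g .$$
For $U\subset M$ open, let $N(V;U)$ be the largest dimension of a subspace of $H^1_0(U)$ on which $Q_V$ is negative definite. Let $N(V)=N(V;M)$. These quantities depend only on the conformal class and on the measure $V\,dA_g$. For pairwise disjoint open sets $U_i$,
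$$\sum_i N(V;U_i)\le N(V). \tag{2.1}$$

We set $\Lambda_0=0$ and denote by $\widehat\Lambda$ the least concave majorant of $(\Lambda_k)_{k\ge0}$. Thus $\widehat\Lambda_k$ is the supremum of $(1-\sigma)\Lambda_a+\sigma\Lambda_b$ over integers $0\le a\le k\le b$ and $\sigma\in[0,1]$ with $k=(1-\sigma)a+\sigma b$. The letters $c,C$ denote positive universal constants, and $x\asymp y$ means $cy\le x\le Cy$.

**Theorem 2.1.** *For every closed connected surface, orientable or not, every conformal class and every $k\ge1$,*
$$\Lambda_k\le\widehat\Lambda_k\le\Big(1+C\big(\Lambda_1/\Lambda_k\big)^{1/5}\Big)\Lambda_k .$$

**Corollary 2.2.** *For $1\le k\le l$,*
$$\frac{\Lambda_l}{l}\le\Big(1+C(\Lambda_1/\Lambda_k)^{1/5}\Big)\frac{\Lambda_k}{k},\qquad 
\Lambda_{k+l}\le\Big(1+C(\Lambda_1/\Lambda_k)^{1/5}\Big)(\Lambda_k+\Lambda_l).$$

*Proof.* Since $\widehat\Lambda$ is concave and vanishes at $0$, it is subadditive and $\widehat\Lambda_k/k$ is nonincreasing. Apply Theorem 2.1. ∎

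The next two theorems show that there is no other restriction on the shape of the sequence. Call a sequence $(a_k)_{k\ge0}$ *$\gamma$-admissible* if it is concave, $a_0=0$, and $k\le a_k\le k+\gamma$ for all $k$.

**Theorem 2.3.** *For every conformal class on the orientable surface of genus $\gamma$, there is a $\gamma$-admissible sequence with $\Lambda_k\asymp a_k$ for all $k\ge1$. Conversely, for every $\gamma$-admissible sequence there is a conformal class in genus $\gamma$ with $\Lambda_k\asymp a_k$ for all $k\ge1$.*

**Theorem 2.4.** *Let $0=a_0<a_1<\dots<a_K$ be a concave sequence. For all large $T$ there is a Riemann surface $M_T$ such that $\Lambda_k(M_T)/T\to a_k$ as $T\to\infty$, for $1\le k\le K$.*

Together with Theorem 2.1, this identifies all limit shapes.

**Corollary 2.5.** *For a function $F:(0,\infty)\to[0,\infty)$, the following are equivalent.*

1. *There are Riemann surfaces $M_j$ and numbers $T_j>0$, $K_j\to\infty$, such that $\Lambda_1(M_j)/T_j\to0$ and $\Lambda_{\lceil tK_j\rceil}(M_j)/T_j\to F(t)$ for every $t>0$.*
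2. *$F$ is concave and nondecreasing.*

The proof of Theorem 2.1 has three steps.

1. We enlarge the class of competitors to potentials of indefinite sign. Cut-off errors can then be absorbed in the potential.
2. We cut any measure into many small pieces, losing little mass, at an energy cost of order $\Lambda_1$ per piece.
3. Given nearly optimal potentials for two indices, we choose on each piece which of them to keep. This produces a competitor for any intermediate index.

## 3. Potentials of indefinite sign and construction of a partition

### 3.1. A variational characterization

The fact that negative parts do not help goes back to [NS] and [GNS]. The maximum principle argument below is the one of [KNPP2].

**Lemma 3.1.** *For every $k\ge0$,*
$$\Lambda_k=\sup\Big\{\int_MV\,dA_g:\ V\in L^2(M),\ N(V)\le k\Big\},$$
*and the supremum may be restricted to smooth nonnegative $V$.*

*Proof.* For $k=0$, test $Q_V$ on constants. Let $k\ge1$. If $\mu>0$ is smooth, then $V=\lambda_k(\mu g)\mu$ satisfies $N(V)\le k$. It therefore suffices to show that $N(V)\le k$ implies $\int V\le\Lambda_k$.

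If $V_j\to V$ in $L^2$, the Sobolev inequality gives
$$\Big|\int(V_j-V)f^2\Big|\le\epsilon_j\Big(D(f)+\int f^2\Big),\qquad\epsilon_j\to0. \tag{3.1}$$
Hence $N\big((V_j-\epsilon_j)/(1+\epsilon_j)\big)\le k$. So we may assume that $|V|\le B$ for some $B$, and also that $\int V>0$.

The set $\{W:|W|\le B,\ N(W)\le k\}$ is weak-$*$ compact. Let $W$ maximize $\int W$ on this set, and let $E=\ker(\Delta+W)$. Elements of $E$ lie in $W^{2,q}$ for every $q<\infty$.

Let $h=W'-W$ with $|W'|\le B$, and consider the form $q_h(\varphi)=\int h\varphi^2$ on $E$. If $q_h$ is negative definite, first order perturbation theory gives $N(W+th)\le k$ for small $t>0$, so $\int h\le0$. Thus the convex set of pairs $(\int h,q_h)$ misses the open cone of pairs $(s,q)$ with $s>0$ and $q<0$.

By separation, there are $\alpha\ge0$ and a finite sum of squares $w=\sum\varphi_i^2$, with $\varphi_i\in E$ and $(\alpha,w)\ne(0,0)$, such that
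$$\int h(\alpha-w)\le0\quad\text{for all such }h.$$
For $h=-B-W$ and $0\ne\varphi\in E$ we have $q_h(\varphi)=-B\int\varphi^2-D(\varphi)<0$. Hence $\alpha\neq0$, and we normalize $\alpha=1$. It follows that, almost everywhere, $W=B$ on $\{w<1\}$ and $W=-B$ on $\{w>1\}$.

Now
$$\Delta w=2\sum|\nabla\varphi_i|^2-2Ww .$$
So $w$ is subharmonic on the open set $\{w>1\}$. This set is not all of $M$, since $\int W>0$, and the maximum principle shows that it is empty. Almost everywhere on $\{w=1\}$ we have $\Delta w=0$, so that $W=\sum|\nabla\varphi_i|^2$ there. Therefore $W\ge0$.

Finally, $Q_W\ge0$ on a closed subspace $X\subset H^1$ of codimension at most $k$. This subspace contains no nonzero constant, so the Poincaré inequality holds on it. Take smooth positive $\mu_j\to W$ in $L^2$. By (3.1), $\int\mu_jf^2\le(1+o(1))D(f)$ on $X$, which gives $\lambda_k(\mu_jg)\ge1-o(1)$. Hence $\int V\le\int W\le\Lambda_k$. ∎

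### 3.2. A separating function

A first eigenfunction may separate only a tiny part of a measure. The next lemma gives a balanced separation at a comparable cost. It uses the duality between eigenvalue maximization and spread-out maps, known for graphs from [SBXD].

**Lemma 3.2.** *Let $p=1/2000$. For every probability measure $\nu$ with bounded density, there are a smooth function $f$ and $s\in\mathbb R$ such that*
$$D(f)\le C\Lambda_1,\qquad\nu\{f\le s\}\ge p,\qquad\nu\{f\ge s+1\}\ge p .$$

*Proof.* For a smooth map $\Psi:M\to\mathbb R^r$, with $r$ arbitrary, put
$$G(\Psi)=D(\Psi)+8\Lambda_1\Big|\int\Psi\,d\nu\Big|^2 .$$
The set
$$\mathcal C=\big\{(|\Psi|^2-1,\ G(\Psi)+t):\ t\ge0\big\}\subset L^2(M)\times\mathbb R$$
is convex, as one sees by considering the maps $(\sqrt\theta\,\Psi_1,\sqrt{1-\theta}\,\Psi_2)$.

We claim that $(0,\Lambda_1)\in\overline{\mathcal C}$. Otherwise the Hahn–Banach theorem gives $V\in L^2$ and $\beta\ge0$ with
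$$\beta G(\Psi)-\int V(|\Psi|^2-1)>\beta\Lambda_1\quad\text{for all }\Psi .$$
Taking $\Psi=0$ gives $\int V>\beta\Lambda_1$. Scaling $\Psi$ gives $\beta G(u)\ge\int Vu^2$ for every scalar function $u$. These two facts exclude $\beta=0$. Then $Q_{V/\beta}\ge0$ on $\{\int u\,d\nu=0\}$, so $N(V/\beta)\le1$. This contradicts Lemma 3.1 and proves the claim.

We can therefore choose $\Psi$ with
$$D(\Psi)\le2\Lambda_1,\qquad\Big|\int\Psi\,d\nu\Big|^2\le\frac14,\qquad\int|\Psi|^2d\nu\ge\frac34,\qquad\int|\Psi|^4d\nu\le2 .$$
Let $\xi$ be a standard Gaussian vector, and let $x,y$ be independent points with law $\nu$, independent of $\xi$. The variable $Z=\langle\xi,\Psi(x)-\Psi(y)\rangle^2$ satisfies $\mathbb EZ\ge1$ and $\mathbb EZ^2\le96$. By the Paley–Zygmund inequality, $\mathbb P(Z\ge1/4)\ge1/200$.

Put $f=2\langle\xi,\Psi\rangle$ and $P(\xi)=(\nu\otimes\nu)\{|f(x)-f(y)|\ge1\}$. Since $\mathbb ED(f)\le8\Lambda_1$, some $\xi$ satisfies
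$$P(\xi)-\frac{D(f)}{3200\,\Lambda_1}\ge\frac1{400}.$$
For this $\xi$ we have $D(f)\le3200\,\Lambda_1$ and $P(\xi)\ge1/400$.

Let $s$ be the least number with $\nu\{f\le s\}\ge p$. If $\nu\{f\ge s+1\}<p$, then $\nu\{s\le f<s+1\}>1-2p$. This gives $P(\xi)<4p<1/400$, a contradiction. ∎

### 3.3. The partition

By a *system* we mean finitely many Lipschitz functions $u_i:M\to[0,1]$ for which the sets $U_i=\{u_i>0\}$ are pairwise disjoint. We write
$$A_i=\{u_i=1\},\qquad E_i=\frac{\pi^2}{4}D(u_i).$$

Disjointly supported test functions are the basis of [Ko] and [GNY]. Here we construct them by recursive bisection, as in separator arguments for graphs, using only the number $\Lambda_1$.

**Proposition 3.3.** *Let $\nu$ be a probability measure with bounded density, let $m\ge1$ and let $0<\delta<1$. There is a system with*
$$\nu(A_i)\le\frac1m,\qquad\sum_i\nu(A_i)\ge1-\delta,\qquad\sum_iE_i\le\frac{Cm}{\delta}\Lambda_1 .$$

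*Proof.* We first describe one cut. Let $A$ be closed with $\nu(A)>0$, and let $0<\eta\le1$. Apply Lemma 3.2 to the normalized restriction of $\nu$ to $A$. Divide $(s,s+1)$ into $J=\lceil3/\eta\rceil$ equal open intervals. For at least one of them, say $I$,
$$\nu\big(A\cap f^{-1}(I)\big)\le\frac3J\nu(A),\qquad\int_{f^{-1}(I)}|\nabla f|^2\le\frac3JD(f).$$
Let $h$ be the composition of $f$ with the continuous function that equals $-1$ to the left of $I$, equals $1$ to the right of $I$, and is affine on $I$. Put $A^\pm=A\cap\{h=\pm1\}$. Then
$$D(h)\le\frac{C\Lambda_1}{\eta},\qquad\nu\big(A\setminus(A^+\cup A^-)\big)\le\eta\,\nu(A),\qquad p\,\nu(A)\le\nu(A^\pm)\le(1-p)\nu(A).$$

Start from $A=M$, and cut every set $A$ with $\nu(A)>1/m$, using
$$\eta=c_0\,\delta\,\big(m\nu(A)\big)^{-1/2},\qquad c_0=1-\sqrt{1-p}.$$
This produces a finite binary tree.

Put $q=(1-p)^{-1}$. For $j\ge0$, consider the sets of the tree with $q^j<m\nu(A)\le q^{j+1}$. None of them descends from another, so they are disjoint, and there are at most $mq^{-j}$ of them. The total discarded mass is therefore at most
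$$\sum_{j\ge0}c_0\delta q^{-j/2}=\delta .$$
The total energy of the functions $h$ is at most
$$\sum_{j\ge0}mq^{-j}\,\frac{C\Lambda_1q^{(j+1)/2}}{c_0\delta}\le\frac{Cm}{\delta}\Lambda_1 .$$

For each leaf, let $u_i$ be the minimum of the functions $(\pm h)_+$ along the path leading to it, with the signs prescribed by the path. If no cut was made, take $u_1=1$. Then $\{u_i=1\}$ is the leaf, and the sets $U_i$ are disjoint. Almost everywhere on $U_i$, $|\nabla u_i|$ equals one of the $|\nabla h|$. Hence $\sum_iD(u_i)\le\sum_hD(h)$. ∎

### 3.4. Patching potentials

**Lemma 3.4.** *Let $(u_i)$ be a system and let $V_i\ge0$ be bounded potentials. If $\sum_iN(V_i;U_i)\le k$, then*
$$\Lambda_k\ge\sum_i\Big(\int_{A_i}V_i\,dA_g-E_i\Big).$$

*Proof.* Put $\chi_i=\sin(\frac\pi2u_i)$ and $\chi_0=\cos(\frac\pi2\sum_iu_i)$. Then
$$\chi_0^2+\sum_i\chi_i^2=1,\qquad e:=|\nabla\chi_0|^2+\sum_i|\nabla\chi_i|^2=\frac{\pi^2}4\sum_i|\nabla u_i|^2 .$$
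Let $V^*=\sum_i\chi_i^2V_i-e$. The IMS localization formula reads
$$Q_{V^*}(f)=D(\chi_0f)+\sum_iQ_{V_i}(\chi_if).$$
Each $Q_{V_i}$ is nonnegative on a subspace of $H^1_0(U_i)$ of codimension $N(V_i;U_i)$. Hence $N(V^*)\le k$, and Lemma 3.1 applies to $V^*$. ∎

## 4. Proofs of Theorems 2.1, 2.3 and 2.4

### 4.1. Interpolation between two indices

**Proposition 4.1.** *Let $a\ge0$, $b\ge1$ and $k\ge0$ be integers. Let $0<\sigma\le1$ and $0<\epsilon<1$.*

*(i) If $k\ge(1-\sigma)a+\sigma b$, then*
$$\Lambda_k\ge(1-\sigma)\Lambda_a+\sigma\Lambda_b-\epsilon(\Lambda_a+\Lambda_b)-C\epsilon^{-2}\Lambda_1 .$$

*(ii) If $k\ge\sigma b$, then*
$$\Lambda_k\ge(1-\epsilon)\sigma\Lambda_b-C\epsilon^{-2}\Lambda_1 .$$

*Proof.* (i) Take smooth $V,V'\ge0$ with $N(V)\le a$ and $N(V')\le b$, and assume $L=\int(V+V')>0$. Apply Proposition 3.3 to $\nu=L^{-1}(V+V')\,dA_g$, with $m=2/\epsilon$ and $\delta=\epsilon/2$. Put
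$$n_i=N(V;U_i),\quad n_i'=N(V';U_i),\quad w_i=\int_{A_i}V-E_i,\quad w_i'=\int_{A_i}V'-E_i .$$

We use a rounding argument of Shapley–Folkman type. Consider the polytope
$$\Big\{x:\ 0\le x_i\le1,\ \ \sum_i\big((1-x_i)n_i+x_in_i'\big)\le k\Big\}.$$
By (2.1), it contains the point $x_i\equiv\sigma$. At this point the affine function $\ell(x)=\sum_i\big((1-x_i)w_i+x_iw_i'\big)$ is at least
$$(1-\sigma)\int V+\sigma\int V'-\delta L-\frac{Cm}{\delta}\Lambda_1 .$$
The maximum of $\ell$ is attained at a vertex, and a vertex has at most one coordinate outside $\{0,1\}$.

At such a vertex, assign $V$ to the pieces with $x_i=0$ and $V'$ to the pieces with $x_i=1$. Discard the remaining piece, if there is one. The total index is at most $k$, and the discarded term of $\ell$ is at most $L/m$. Lemma 3.4 gives
$$\Lambda_k\ge(1-\sigma)\int V+\sigma\int V'-\epsilon L-C\epsilon^{-2}\Lambda_1 .$$
Letting $\int V\to\Lambda_a$ and $\int V'\to\Lambda_b$ proves (i).

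(ii) Take $V'$ as above with $L=\int V'>0$. Apply Proposition 3.3 to $\nu=L^{-1}V'dA_g$, with $m=2/(\epsilon\sigma)$ and $\delta=\epsilon/2$. Repeat the argument with $n_i=w_i=0$, omitting from the system the pieces with $x_i=0$. We obtain
$$\Lambda_k\ge\sigma\Big((1-\delta)L-\frac{Cm}{\delta}\Lambda_1\Big)-\frac Lm=(1-\epsilon)\sigma L-4C\epsilon^{-2}\Lambda_1 .$$
Let $L\to\Lambda_b$. ∎

The error in (ii) does not depend on $\sigma$, because only the selected pieces are paid for.

### 4.2. Proof of Theorem 2.1

Fix $k\ge1$ and $0<\epsilon\le1/2$, and let $K=\lceil1/\epsilon\rceil$. For $a<k<b$, write
$$S(a,b)=\Lambda_a+\frac{k-a}{b-a}(\Lambda_b-\Lambda_a).$$
We must bound $S(a,b)$ uniformly in $a$ and $b$.

Apply Proposition 4.1(ii) with $\sigma=1/K$ and with $1/2$ in place of $\epsilon$. Since $\Lambda_1\le\Lambda_k$, this gives $\Lambda_{Kk}\le CK\Lambda_k$.

Suppose first that $b\le Kk$. Proposition 4.1(i), with $\epsilon^2$ in place of $\epsilon$, gives
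$$S(a,b)\le\Lambda_k+2\epsilon^2\Lambda_{Kk}+C\epsilon^{-4}\Lambda_1\le(1+C\epsilon)\Lambda_k+C\epsilon^{-4}\Lambda_1 . \tag{4.1}$$

Suppose next that $b>b':=Kk$. Then $a/b<\epsilon$, so
$$S(a,b)\le\frac1{1-\epsilon}\Big(\Lambda_a+(k-a)\frac{\Lambda_b}{b}\Big).$$
Moreover,
$$\frac{k-a}{b'}\le\frac{k-a}{b'-a}\le\frac1K\le\epsilon .$$
Using Proposition 4.1(ii) with $\sigma=b'/b$, we find
$$S(a,b')\ge(1-\epsilon)\Lambda_a+\frac{k-a}{b'}\Lambda_{b'}\ge(1-\epsilon)\Big(\Lambda_a+(k-a)\frac{\Lambda_b}b\Big)-C\epsilon^{-2}\Lambda_1 .$$
Hence $(1-\epsilon)^2S(a,b)\le S(a,b')+C\epsilon^{-2}\Lambda_1$. Since (4.1) applies to $S(a,b')$, the same bound holds for $S(a,b)$ with a larger $C$.

We have shown that
$$\widehat\Lambda_k\le(1+C\epsilon)\Lambda_k+C\epsilon^{-4}\Lambda_1 .$$
Taking $\epsilon=\frac12(\Lambda_1/\Lambda_k)^{1/5}$ completes the proof. ∎

### 4.3. Connected sums

The following degeneration formula is essentially known; see [CE] and [KM]. Lemma 3.4 gives a short proof.

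**Lemma 4.2.** *Let $M_1,\dots,M_r$ be closed Riemann surfaces, and put*
$$S_k=\max\Big\{\sum_i\Lambda_{k_i}(M_i):\ \sum_ik_i\le k\Big\}.$$
*There are conformal structures $M^L$ on their connected sum such that $\Lambda_k(M^L)\to S_k$ as $L\to\infty$, for every $k$.*

*Proof.* Join $M_i$ to $M_{i+1}$ by identifying coordinate annuli through $zw=e^{-L}$, using disjoint coordinate disks. Each neck is a cylinder of length $L$ and circumference $2\pi$. The part of $M^L$ formed by the $i$-th summand and its adjacent necks embeds conformally in $M_i$.

For the lower bound, take smooth $V_i\ge0$ on $M_i$ with $N(V_i)\le k_i$. Let $u_i$ equal $1$ on the $i$-th summand and on the first quarter of each adjacent neck, and let it decrease linearly to $0$ along the second quarter. Then $E_i\to0$ and $\int_{A_i}V_i\to\int_{M_i}V_i$. Lemma 3.4 gives $\liminf\Lambda_k(M^L)\ge S_k$.

For the upper bound, let $V\ge0$ be smooth on $M^L$ with $N(V)\le k$. Divide each neck into $J=\lfloor\sqrt L\rfloor$ equal cylinders, and select one that carries at most $1/J$ of the total mass $\int V$. Let $u_i$ equal $1$ on the $i$-th component of the complement of the selected cylinders, and let it decrease linearly to $0$ at their middle circles.

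Then $E_i=O(L^{-1/2})$, and the numbers $k_i=N(V;U_i)$ have sum at most $k$. Lemma 3.4, applied on $M_i$ to the single function $u_i$, gives $\int_{A_i}V\le\Lambda_{k_i}(M_i)+E_i$. Summing over $i$,
$$\Big(1-\frac rJ\Big)\int V\le S_k+O(rL^{-1/2}).$$
This proves the upper bound. ∎

### 4.4. Proof of Theorem 2.3

Given a conformal class, put $a_k=\min(\widehat\Lambda_k/8\pi,\ k+\gamma)$. This sequence is $\gamma$-admissible by (1.1). By Theorem 2.1 and (1.2), $a_k\asymp\Lambda_k$.

For the converse we use Mirzakhani's theorem [Mi]: in every sufficiently large genus there is a closed hyperbolic surface with $\lambda_1\ge c$. Together with (1.1) and (1.2), it provides in every genus $h\ge0$ a Riemann surface $X_h$ with
$$\Lambda_n(X_h)\asymp h+n\quad\text{for all }n\ge1. \tag{4.2}$$

Let $(a_k)$ be $\gamma$-admissible. If $\gamma=0$, take the sphere. Otherwise put $d_i=a_i-a_{i-1}$. These increments are nonincreasing. They are all at least $1$, since otherwise $a_k<k$ for large $k$. Also $\sum_i(d_i-1)\le\gamma$.

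Put $h_i=\lfloor d_i\rfloor-1$. Form the connected sum of the surfaces $X_{h_i}$ with $h_i>0$ and of $\gamma-\sum_ih_i$ copies of $X_1$. It has genus $\gamma$. At most $k$ summands contribute to $S_k$, so (4.2) and (1.1) give
$$S_k\asymp k+\sum_{i\le k}h_i=\sum_{i\le k}\lfloor d_i\rfloor\asymp a_k .$$
By Lemma 4.2, for long enough necks we have $\Lambda_k\asymp a_k$ for $1\le k\le\gamma$. For $k>\gamma$, both sides are comparable to $k$, by (1.1), (1.2) and admissibility. ∎

### 4.5. Proofs of Theorem 2.4 and Corollary 2.5

The lemma in the Appendix provides Riemann surfaces $Y_n$ with
$$\Lambda_1(Y_n)\sim\Lambda_K(Y_n)\sim\pi n\quad\text{as }n\to\infty .$$
Put $d_i=a_i-a_{i-1}$ and $M_i=Y_{\lfloor Td_i/\pi\rfloor}$ for $1\le i\le K$. Then $\Lambda_j(M_i)=T(d_i+o(1))$ for $1\le j\le K$. Since the $d_i$ are nonincreasing,
$$S_k=T\big(d_1+\dots+d_k+o(1)\big)=T\big(a_k+o(1)\big)\quad\text{for }k\le K .$$
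Theorem 2.4 now follows from Lemma 4.2.

We turn to Corollary 2.5. Assume (1). Theorem 2.1 shows that $\widehat\Lambda_{\lceil tK_j\rceil}(M_j)/T_j\to F(t)$ as well. Concavity and monotonicity pass to the limit, which gives (2).

Assume (2). Put $F_j(t)=\min(F(t),jt)+t/j$, with $F_j(0)=0$. The sequence $a_k=F_j(k/j^2)$, $0\le k\le j^3$, is concave and strictly increasing. By Theorem 2.4 there are $M_j$ and $T_j$ with $|\Lambda_k(M_j)/T_j-a_k|\le1/j$ on this range. Since $a_1\le2/j$ and $F$ is continuous, (1) holds with $K_j=j^2$. ∎

## Appendix

Let $Y$ be the Bolza surface with its hyperbolic metric. It has area $4\pi$ and $\lambda_1(Y)>1/4$.

Magee, Puder and van Handel [MPH] proved the following for every closed hyperbolic surface and every $\epsilon>0$: with probability tending to one, a random cover of degree $n$ has no new eigenvalue below $1/4-\epsilon$. We may therefore fix connected covers $Y_n\to Y$ of degree $n$, for all large $n$, with $\lambda_1(Y_n)\ge1/4-o(1)$.

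**Lemma.** *For each fixed $K\ge1$, $\Lambda_K(Y_n)=\pi n+o(n)$.*

*Proof.* The hyperbolic metric gives the lower bound. For the upper bound we average the test functions of Cheng's comparison theorem [Ch].

Fix $\epsilon>0$. Choose a radial function $\varphi$ on the hyperbolic plane, supported in a ball of radius $R$, with $\int\varphi^2=1$ and $D(\varphi)\le1/4+\epsilon$. For $x\in Y_n$ with a lift $\tilde x$, put
$$\psi_x(y)=\Big(\sum_{\tilde y}\varphi\big(d(\tilde x,\tilde y)\big)^2\Big)^{1/2},$$
where the sum runs over the lifts of $y$. Then $\psi_x$ is supported in $B(x,R)$ and $D(\psi_x)\le1/4+\epsilon$. Moreover, $\int\psi_x(y)^2\,dA(x)=1$ for every $y$.

Let $V\ge0$ be smooth with $N(V)\le K$. By (2.1), the set $\mathcal B=\{x:Q_V(\psi_x)<0\}$ contains at most $K$ points at mutual distance greater than $2R$. It therefore lies in $K$ closed balls of radius $2R$. Let $\mathcal Z$ be the union of the concentric balls of radius $3R$. Since $\psi_x$ vanishes outside $\mathcal Z$ for $x\in\mathcal B$,
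$$\int_{Y_n\setminus\mathcal Z}V\le\int_{x\notin\mathcal B}\Big(\int V\psi_x^2\Big)dA(x)\le\Big(\frac14+\epsilon\Big)4\pi n .$$

Fix $r$ smaller than the injectivity radius of $Y$. The set $\mathcal Z$ is covered by disks of radius $r/2$, whose number is bounded independently of $n$. Each concentric disk of radius $r$ embeds conformally in the sphere. Lemma 3.4, applied on the sphere with one fixed cut-off, bounds the integral of $V$ over each small disk by $\Lambda_K(\mathbb S^2)$ plus a constant depending only on $r$.

Hence $\Lambda_K(Y_n)\le(1+4\epsilon)\pi n+O(1)$. Since $\epsilon$ is arbitrary, the lemma follows. ∎
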